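# On the number of deformation types of diffeomorphic algebraic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the largest number of deformation types of minimal surfaces of general type with $K^2\le y$ on a single smooth four-manifold is $y^{\Theta(y)}$. This order of growth is attained by unramified covers of one surface, with symplectomorphic canonical symplectic structures. The proof uses Belyi maps, double covers of products of curves, and a degree estimate on Hurwitz spaces.

## 0. Introduction

For a closed oriented smooth four-manifold $X$, let $\mathcal M_X$ be the moduli space of minimal surfaces of general type orientedly diffeomorphic to $X$. Its connected components are the deformation types of such surfaces. They are finite in number [Gi], because $K^2=2e(X)+3\sigma(X)$ depends only on $X$. Manetti [Ma2, Theorem A] proved that their number is unbounded as $X$ varies, even among manifolds with $b_1=0$. We determine how fast it can grow.

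**Theorem A.** *Let $\mu(y)$ be the largest number of connected components of $\mathcal M_X$, for $X$ with $2e(X)+3\sigma(X)\le y$. There is a constant $\kappa$ such that, for all sufficiently large $y$,*
$$y^{\,y/1000}\ \le\ \mu(y)\ \le\ y^{\,\kappa y}.$$

The upper bound holds for the number of all deformation types with $K^2\le y$. So, up to the constant in the exponent, one smooth manifold accounts for the growth of the whole moduli space.

The same order of growth occurs on one symplectic manifold. If $K_S$ is ample, the Kähler forms in the class $c_1(K_S)$ define the *canonical symplectic structure* of $S$ [Ca4].

**Theorem B.** *There are a smooth projective surface $S$ with ample canonical bundle and a constant $a>0$ with the following property. For every $n\ge1$, $S$ has at least $a\,(n-1)!$ connected unramified covers of degree $n$ which are all canonically symplectomorphic, and no two of which are deformation equivalent.*

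After Manetti's work, examples based on complex conjugation were found in [KK] and [Ca3]. Catanese and Wajnryb [CW] obtained arbitrarily many deformation types on a simply connected manifold, and Catanese [Ca4] proved that Manetti's surfaces are canonically symplectomorphic. Recently the two Horikawa families with $K^2=16m$ were shown to be diffeomorphic [AK] and canonically symplectomorphic [AAK]. In these papers the number of deformation types exhibited on one manifold is at most polynomial in $K^2$. For homeomorphic surfaces, [Ma1] gives $y^{c\log y}$ types. With no condition on the topology, Lönne and Penegini [LP] obtain $\exp(y^{1/2-\epsilon})$ types. Catanese [Ca2] proved the upper bound $y^{77y^2}$ for regular surfaces.

Our examples differ from Manetti's in one respect: their first Betti number grows linearly with $K^2$. We do not know whether superexponential growth is possible with $b_1=0$. Proposition 4.4 shows that it is impossible for regular surfaces carrying a fibration of bounded genus.

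Here is the idea of the construction. Take a Belyi map $f\colon B\to\mathbb P^1$ and a map $\varphi\colon C\to\mathbb P^1$ of degree $7$. Our surface is birational to a double cover of $B\times C$ branched along $\{f(b)=\varphi(c)\}$ and three horizontal curves. If $C$ has genus $16$, a base point free linear series of degree $7$ on $C$ must be a pencil. This forces every deformation of the surface to remember $f$. On the other hand, $\varphi$ can be chosen so that the fibration over $B$ is smoothly trivial over most handles of $B$. Unramified covers of $B$ taken along these handles give many Belyi maps and only one four-manifold.

Several ingredients come from earlier work. Special linear series were used to disconnect spaces of branch curves in [Ma2], and triangle curves to separate components of moduli spaces in [BCG]. The persistence of irrational pencils is due to Siu, Beauville and Catanese (see [Ca1]). Counting covers through a free quotient is the method of [BGLM]. Section 1 uses Thurston's construction of symplectic forms [Th]; canonical forms which split over part of the base also appear in [AAK, §2]. Hurwitz spaces were used to count curves over finite fields in [JK].

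Section 1 is topological. Sections 2 and 3 describe the double covers and their deformations. Section 4 contains the upper bounds and is independent of the others. The theorems are proved in Section 5.

*Notation.* We work over $\mathbb C$. A *fibration* is a surjective morphism with connected fibres onto a smooth projective curve. Numerical equivalence is written $\equiv$, and RDP means rational double point. For standard facts on surfaces we refer to [BPV].

## 1. Unramified base changes of fibred surfaces

Let $\pi\colon S\to\Gamma$ be a fibration of a smooth projective surface, with general fibre $F$. For an unramified cover $B\to\Gamma$ put $S_B=S\times_\Gamma B$.

**Definition 1.1.** A *product region of genus $r$* is a compact subsurface $\Sigma\subset\Gamma$ of genus $r\ge1$, with connected boundary, such that $\pi$ is a smoothly trivial bundle over a neighbourhood of $\Sigma$. An unramified cover of $\Gamma$ is *supported in $\Sigma$* if it is connected over $\Sigma$ and trivial over $\Gamma-\operatorname{int}\Sigma$.

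**Lemma 1.2.** *At least $(n!)^{r-1}$ subgroups of index $n$ of $\pi_1(\Gamma)$ define covers supported in $\Sigma$.*

*Proof.* Collapse $\Gamma-\operatorname{int}\Sigma$ to a point. The resulting closed surface has genus $r$, so its fundamental group surjects onto a free group of rank $r$. Let the first free generator act on $\{1,\dots,n\}$ as the cycle $(1\,2\cdots n)$, and the others arbitrarily. The corresponding covers are supported in $\Sigma$. The stabilizer of $1$ determines the action, because the first generator determines the numbering of its cosets. □

**Proposition 1.3.** *The surfaces $S_B$, for $B\to\Gamma$ of degree $n$ and supported in $\Sigma$, are all orientedly diffeomorphic. Suppose moreover that $\omega$ is a symplectic form on $S$ which, near $\pi^{-1}(\Sigma)\cong\Sigma\times F$, is the sum of area forms on the two factors. Then the pull-backs of $\omega$ to these surfaces are symplectomorphic.*

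*Proof.* The surface $S_B$ is obtained by gluing $n$ copies of $S-\pi^{-1}(\operatorname{int}\Sigma)$ to $\Sigma_B\times F$, where $\Sigma_B$ is the preimage of $\Sigma$. The surface $\Sigma_B$ is connected and has Euler number $n\,e(\Sigma)$. It has $n$ boundary components, each with a collar identified with a collar of $\partial\Sigma$.

For two covers $B,B'$, these identifications extend to an orientation preserving diffeomorphism $\Sigma_B\to\Sigma_{B'}$. Its product with $\mathrm{id}_F$ extends by the identity to a diffeomorphism $S_B\to S_{B'}$. In the symplectic case $\Sigma_B$ and $\Sigma_{B'}$ have the same area. By Moser's theorem [Mo] we can make the diffeomorphism between them area preserving, without changing it near the boundary. □

**Proposition 1.4.** *Assume that $K_S$ is ample and that $\Gamma$ contains a product region of genus $r<g(\Gamma)$. Then there are an unramified cover $\Gamma_1\to\Gamma$ and a product region $\Sigma_1\subset\Gamma_1$ of genus $r$ with the following property. For each $n$, the surfaces $S_B$, with $B\to\Gamma_1$ of degree $n$ and supported in $\Sigma_1$, are canonically symplectomorphic.*

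*Proof.* Let $U$ be the union of the product region $\Sigma$ and an open collar, with $\pi^{-1}(U)\cong U\times F$. Choose $\delta>0$ such that $K_S-\delta F$ is represented by a Kähler form $\eta$. Over $U$ the class of $F$ vanishes, and the class of $-K_S$ is the Euler class of the vertical tangent bundle. Hence
$$\eta=\omega_F+d\beta\quad\text{on }U\times F,$$
where $\omega_F$ is an area form on $F$.

Let $\chi\colon U\to[0,1]$ have compact support and equal $1$ near $\Sigma$. Put $\eta_s=\eta-s\,d(\chi\beta)$ for $0\le s\le1$. On the fibres over $U$ this form restricts to $(1-s\chi)\eta+s\chi\,\omega_F$, which is positive.

Let $\tau\ge0$ be a $2$-form of integral $1$, compactly supported in $U$ and positive on $\operatorname{supp}\chi$. We have
$$(\eta_s+A\pi^*\tau)^2=\eta_s^2+2A\,\eta_s\wedge\pi^*\tau .$$
By compactness there is $A_0>0$ such that this is positive for all $A\ge A_0$ and all $s$.

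Since $r<g(\Gamma)$, there is a connected cyclic unramified cover $\Gamma_1\to\Gamma$ of degree $k\ge A_0/\delta$ which is trivial over $U$. Fix one lift $U_1\supset\Sigma_1$ of $U\supset\Sigma$. Pull $\eta$ back to $S_{\Gamma_1}$, where its class is $K-k\delta F$. Over $U_1$ only, replace it by $\eta_s+k\delta\,\pi^*\tau$.

This gives a path $\omega_s$ of symplectic forms in the canonical class of $S_{\Gamma_1}$. The form $\omega_0$ is Kähler, and $\omega_1=\omega_F+k\delta\,\pi^*\tau$ near $\pi^{-1}(\Sigma_1)$. By Moser's theorem, the pull-back of $\omega_1$ to any $S_B$ represents the canonical symplectic structure. Now apply 1.3. □

## 2. Triangle pairs and double covers of products

Put $(x_1,x_2,x_3)=(0,1,\infty)$ and $(e_1,e_2,e_3)=(3,3,7)$.

**Definition 2.1.** A *triangle pair* $(B,f)$ is a smooth connected projective curve $B$ with a map $f\colon B\to\mathbb P^1$ of even degree $N$, which has ramification index $e_i$ at every point over $x_i$ and is unramified elsewhere.

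An *admissible datum* is a smooth connected projective curve $C$ of genus $16$, with points $c_1,c_2,c_3$ and a map $\varphi\colon C\to\mathbb P^1$ of degree $7$, such that $\varphi^*(x_i)\ge e_ic_i$ for $i=1,2,3$.

Isomorphism classes of triangle pairs correspond to conjugacy classes of torsion free subgroups of even index in the Fuchsian triangle group of type $(3,3,7)$. In particular there are triangle pairs of arbitrarily large genus $g$. The degree $N$ is a multiple of $42$, and $g-1=2N/21$. So $g$ is odd and $g\ge5$.

Given a triangle pair and an admissible datum, define curves in $B\times C$ by
$$D^0=\{f(b)=\varphi(c)\},\qquad H_i=B\times\{c_i\},\qquad D(f,\varphi)=D^0+H_1+H_2+H_3 .$$
The curve $D=D(f,\varphi)$ is reduced. The set $D^0\cap H_i=f^{-1}(x_i)\times\{c_i\}$ consists of $N/e_i$ points. At each of them $D$ has local equation
$$v\,(u^{e_i}-v^{l})=0, \tag{2.2}$$
where $l\ge e_i$ is the ramification index of $\varphi$ at $c_i$. The multiplicity of $D$ there is the even number $e_i+1$.

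Let $Y\to B\times C$ be the blow-up of all these points, and let $E_i$ be the sum of the exceptional curves over $H_i$. We denote strict transforms by a tilde. By (2.2), $\tilde H_i$ is a connected component of $\tilde D$, and $\tilde H_i^2=-N/e_i$.

The bundle $\mathcal O(D)$ is the exterior product of line bundles of even degrees $N$ and $10$. Hence there are line bundles $L$ on $Y$ with $2L\sim\tilde D$. Each of them defines a normal double cover $W\to Y$ branched along $\tilde D$.

**Lemma 2.3.** *The bundle $K_W$ is ample, $K_W^2=974(g-1)$, and $\chi(\mathcal O_W)$ is a number $\chi_N$ depending only on $N$.*

*Proof.* Let $F$ and $G$ be the classes on $Y$ of $\{b\}\times C$ and $B\times\{c\}$. Then $K_W$ is the pull-back of
$$K_Y+L\equiv\tfrac{29N}{42}F+35G-E_1-E_2-3E_3\equiv\tfrac{29N}{42}F+30G+\tilde H_1+\tilde H_2+3\tilde H_3 .$$
By the first expression, this class is positive on the exceptional curves and has degrees $15N/42$, $15N/42$, $11N/42$ on $\tilde H_1,\tilde H_2,\tilde H_3$. By the second, it is positive on every other curve. Its square is $974N/21$. Nakai's criterion now gives the first assertion, and $K_W^2=2(K_Y+L)^2$ gives the second. The third follows from $\chi(\mathcal O_W)=2\chi(\mathcal O_Y)+\frac12L(L+K_Y)$. □

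**Definition 2.4.** A surface is *of type $f$* if it is the minimal resolution of a double cover $W$ as above with at most RDPs, for some admissible datum and some $L$.

Such a surface is minimal of general type, with canonical model $W$. By the *branch curve* of a morphism of degree $2$ onto a smooth surface we mean the reduced branch divisor of its Stein factorization.

**Lemma 2.5.** *Let $X$ be a minimal surface of general type with $\chi(\mathcal O_X)=\chi_N$. Suppose there is a morphism $X\to B\times C$ of degree $2$ with branch curve $D(f,\varphi)$, for some admissible datum. Then $X$ is of type $f$.*

*Proof.* Since the multiplicities $e_i+1$ are even, the normalization of $Y$ in the function field of $X$ is branched exactly along $\tilde D$. It is therefore one of the surfaces $W$. The equality $\chi(\mathcal O_X)=\chi(\mathcal O_W)$ shows that its singularities are rational. They are double points, hence RDPs. As $K_W$ is ample, $W$ is the canonical model of $X$. □

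We now fix a special admissible datum $\psi\colon C_*\to\mathbb P^1$. Choose a closed disc $\Delta\subset\mathbb C$ containing $0$ and $1$ in its interior, and $34$ points of $\mathbb C-\Delta$. Prescribe the following monodromy:

- $(123)$ at $0$ and $(456)$ at $1$, along paths inside $\Delta$;
- a $7$-cycle at $\infty$;
- transpositions at the $34$ points.

Every even permutation of $7$ letters is a product of $34$ transpositions, so the total product can be made trivial. Riemann's existence theorem gives a connected cover $\psi$, and Hurwitz's formula gives $g(C_*)=16$. Let $c_i$ be the unique ramification point over $x_i$.

For this datum $\tilde D$ is smooth. Indeed $l=e_i$ in (2.2), and there is no other point $(b,c)\in D^0$ at which both $f$ and $\psi$ ramify. We write $S_f$ for the smooth surface $W$ obtained from $\psi$ and any choice of $L$.

**Lemma 2.6.** *The pull-back $H^1(B\times C_*,\mathbb C)\to H^1(S_f,\mathbb C)$ is an isomorphism.*

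*Proof.* We must show that $H^1(Y,-L)=0$.

First, $D^0$ is irreducible. Since $f$ is unramified over the $34$ simple branch points of $\psi$, the monodromy group of $D^0\to B$ contains all conjugates of the corresponding transpositions under the monodromy group of $\psi$. They generate a nontrivial normal subgroup of a transitive group of prime degree, and such a subgroup is transitive.

Next, $(\tilde D^0)^2=14N-\sum e_iN=N>0$, so $\tilde D^0$ is nef and big. Since $L\equiv\frac12\tilde D^0+\frac12\sum\tilde H_i$ and $\sum\tilde H_i$ is smooth, the Kawamata–Viehweg vanishing theorem applies. □

**Proposition 2.7.** *The fibration $S_f\to B$ has a product region of genus $g-3$.*

*Proof.* The preimage $\psi^{-1}(\Delta)$ has three components $\Delta_1,\Delta_2,\Delta_3$, of degrees $3,3,1$ over $\Delta$. The first is branched only over $0$, and the second only over $1$. Let $\Delta^\circ$ be the interior of $\Delta$. For
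$$z\in P=(\Delta^\circ-\{0\})\times(\Delta^\circ-\{1\})\times\Delta^\circ$$
consider the set of ten distinct points
$$Q(z)=\{c_1,c_2,c_3\}\cup\bigcup_{j=1}^3\big(\psi^{-1}(z_j)\cap\Delta_j\big).$$

Put $U=f^{-1}(\Delta^\circ-\{0,1\})$. The fibre of $S_f$ over $b\in U$ is a double cover of $C_*$ branched at $Q(f(b),f(b),f(b))$. So over $U$ the monodromy of the pair formed by $C_*$ and the ten points factors through $\pi_1(P)=\mathbb Z^2$. The complement of $U$ is a disjoint union of closed discs and points. Hence $U$ contains a compact subsurface of genus $g$ with connected boundary.

On a compact oriented surface of genus $\gamma$ with connected boundary, any class in $H^1(\,\cdot\,,\mathbb Z)$ or $H^1(\,\cdot\,,\mathbb Z/2)$ is a multiple of the intersection number with a nonseparating simple closed curve. It therefore vanishes on a subsurface of genus $\gamma-1$ with connected boundary.

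Applying this twice, we find a subsurface of genus $g-2$ over which the monodromy of the pair is trivial. There the monodromy of $S_f\to B$, in the mapping class group of the fibre, lies in the subgroup generated by the covering involution. A third application makes it trivial over a subsurface of genus $g-3$. This subsurface retracts onto a graph, so the bundle is smoothly trivial over a neighbourhood of it. □

## 3. Deformations in the large of the surfaces $S_f$

The purpose of this section is to prove the following.

**Theorem 3.1.** *Every surface deformation equivalent to $S_f$ is of type $f$.*

Such a surface is minimal of general type, and is joined to $S_f$ by a chain of smooth proper families over discs. We first show that its map to a product of curves persists, by the isotropic subspace argument of [Ca1].

**Lemma 3.2.** *A surface $X$ deformation equivalent to $S_f$ has exactly two fibrations over curves of genus $\ge2$, and their bases have genera $g$ and $16$. In a smooth proper family $\mathcal X\to T$ of such surfaces over a disc, these fibrations are induced, locally on $T$, by holomorphic maps from $\mathcal X$ to smooth families of curves $\mathcal B\to T$ and $\mathcal C\to T$.*

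*Proof.* By 2.6 we have $H^1(X,\mathbb C)=V_B\oplus V_C$. The summands are defined over $\mathbb Q$, and they generate a subalgebra isomorphic to $H^*(B\times C_*,\mathbb C)$.

If $\alpha\cup\beta=0$, then $\alpha_B\otimes\beta_C=\beta_B\otimes\alpha_C$. When $\alpha$ and $\beta$ are independent, this forces both to lie in $V_B$ or both to lie in $V_C$. Hence the union of the planes in $H^1(X,\mathbb C)$ on which the cup product vanishes is $V_B\cup V_C$.

The circle action defining the Hodge structure preserves cup products, so it preserves this union. Since the circle is connected, $V_B$ and $V_C$ are Hodge substructures.

Fourfold products of elements of $V_B$ vanish. For holomorphic forms $\alpha,\beta\in V_B$ we get $\int\alpha\wedge\beta\wedge\bar\alpha\wedge\bar\beta=0$, and therefore $\alpha\wedge\beta=0$. By the Castelnuovo–de Franchis theorem, $V_B$ is pulled back by a fibration. The same holds for $V_C$.

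For any fibration over a curve of genus $\ge2$, the pull-back of $H^1$ is a union of planes as above. So it lies in $V_B$ or in $V_C$. This shows that the two bases have genera $g$ and $16$, and that there is no other such fibration.

In a family, the spaces $V_B$ form a variation of Hodge structure, with an associated family of abelian varieties $\mathcal J\to T$. Integration from a local section gives a holomorphic map $\mathcal X\to\mathcal J$. On $X_t$ it is the fibration $X_t\to B_t$ followed by the Abel–Jacobi embedding.

Let $\mathcal X\to\mathcal B\to\mathcal J$ be the Stein factorization. The fibre of the normal surface $\mathcal B$ over $t$ is reduced, because $X_t$ is reduced. It maps bijectively to the smooth curve $B_t$, so it is isomorphic to $B_t$. Thus $\mathcal B\to T$ is smooth. The family $\mathcal C$ is constructed in the same way. □

Since $g$ is odd, $g\ne16$. So for a surface of type $f$ the two fibrations are the projections to $B$ and to $C$, in this order.

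Now let $\mathcal X\to T$ be a family as in 3.2, over a small disc, with at least one fibre of type $f$. The map $\rho\colon\mathcal X\to\mathcal B\times_T\mathcal C$ has degree $2$ on every fibre. Let $\mathcal D$ be the branch divisor of its Stein factorization. It contains no fibre $B_t\times C_t$, and we denote its restriction to that fibre by $D_t$.

**Lemma 3.3.** *For every $t$, the divisor $D_t$ is reduced and is the branch curve of $\rho_t$.*

*Proof.* The branch curve of $\rho_t$ is the sum of the components of odd multiplicity of $D_t$. It equals $D_t$ for general $t$, since $\mathcal D$ is reduced. Its cohomology class is $\rho_{t*}K_{X_t}-2K_{B_t\times C_t}$, which is constant in $t$, and so is the class of $D_t$. For every $t$ the difference of the two divisors is therefore effective and cohomologous to zero. Hence it is zero. □

*Proof of 3.1.* It suffices to show that the set of $t$ for which $X_t$ is of type $f$ is open and closed. By 2.5 we only have to determine the curves $D_t$. Steps 1–3 prove openness; there we assume that $X_0$ is of type $f$, with canonical model $W$, and we shrink $T$ whenever necessary.

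*Step 1. The horizontal curves persist.* The covering involution of $\rho$ acts on relative pluricanonical forms. So it acts biregularly on the relative canonical model of $\mathcal X\to T$, whose central fibre is $W$.

Let $R_i\subset W$ be the curve over $\tilde H_i$. It lies in the smooth locus of $W$ and is a connected component of the fixed locus. Moreover $2R_i^2=-N/e_i$.

In a smooth family, the fixed locus of a fibre preserving involution is smooth over the base. Therefore $R_i$ moves in a family of smooth fixed curves $R_{i,t}\subset X_t$, with $2R_{i,t}^2=-N/e_i$. These curves have degree $1$ over $B_t$ and degree $0$ over $C_t$. Their images are curves $H_{i,t}=B_t\times\{c_i(t)\}$, and
$$D_t=D_t^0+H_{1,t}+H_{2,t}+H_{3,t}.$$
Like $D_0^0$, the curve $D^0_t$ contains no fibre of either projection.

*Step 2. The curve $D^0_t$ is a fibre product.* Its class has no component in $H^1(B_t)\otimes H^1(C_t)$. Hence $\mathcal O(D_t^0)=M_t\boxtimes\Lambda_t$, with $\deg M_t=N$ and $\deg\Lambda_t=7$. Both bundles are base point free, since $D_t^0$ contains no fibre.

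If $h^0(\Lambda_t)\ge3$, then, $7$ being prime, $|\Lambda_t|$ maps $C_t$ birationally onto a curve of degree $7$. Such a curve has genus at most $15$, which is a contradiction. Thus $h^0(\Lambda_t)=2$.

By the Künneth formula, $D_t^0=\{f_t(b)=\varphi_t(c)\}$ for maps $f_t$ and $\varphi_t$ of degrees $N$ and $7$. By Grauert's theorem we can take $\varphi_t$, and hence $f_t$, holomorphic in $t$, with $f_0=f$. After a change of coordinate on $\mathbb P^1$ depending on $t$, we have $\varphi_t(c_i(t))=x_i$.

*Step 3. The ramification persists.* Blow up the isolated fixed points of the involution of $X_t$, and let $Z_t$ be the quotient. It is a smooth surface with a birational morphism to $B_t\times C_t$. The branch curve in $Z_t$ is smooth, so the strict transforms of $D^0_t$ and $H_{i,t}$ are disjoint.

The strict transform of $H_{i,t}$ has self-intersection $2R_{i,t}^2=-N/e_i$. Therefore exactly $N/e_i$ of the blow-ups composing $Z_t\to B_t\times C_t$ are centred on $H_{i,t}$ or on its strict transforms.

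Every point of $D^0_t\cap H_{i,t}=f_t^{-1}(x_i)\times\{c_i(t)\}$ must be blown up. The divisor $f_t^*(x_i)$ has degree $e_i$ near each of the $N/e_i$ points of $f^{-1}(x_i)$. It follows that $f_t^{-1}(x_i)$ consists of exactly $N/e_i$ points, each of index $e_i$. It also follows that at each of them a single blow-up separates $D_t^0$ from $H_{i,t}$.

Locally these two curves are $u^{e_i}=v^l$ and $v=0$, where $l$ is the index of $\varphi_t$ at $c_i(t)$. One blow-up separates them only if $l\ge e_i$. So $\varphi_t$ is admissible.

By Hurwitz's formula $f_t$ has no further ramification. Thus the maps $f_t$ form a family of unramified covers of $\mathbb P^1-\{0,1,\infty\}$, and $(B_t,f_t)\cong(B,f)$. This proves openness.

*Step 4. Closedness.* Suppose that $X_{t_n}$ is of type $f$ for a sequence $t_n\to0$, with $t_n\neq0$. The moduli map of $\mathcal B\to T$ is constant on this sequence, hence constant. So we may assume that $\mathcal B=B\times T$.

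The group $\operatorname{Aut}(B)$ is finite. After passing to a subsequence and changing the trivialization, we have $D_{t_n}=D(f,\varphi_n)$. We may also assume that the marked points $c_{i,n}$ converge to points $c_i\in C_0$. Dividing local equations of $D_{t_n}$ by those of the horizontal components and passing to the limit, we get
$$D_0=D_0^0+\sum_i B\times\{c_i\},$$
where $D_0^0$ is the limit of the divisors $D^0_{t_n}$. By 3.3, the points $c_i$ are distinct and $D_0^0$ does not contain $B\times\{c_i\}$.

If $D_0^0$ does not contain $B\times\{c\}$, it cuts on this curve a limit of fibres of $f$, that is, a fibre of $f$. For $c=c_i$ this fibre is $f^*(x_i)$. Since $f^*(x_1)$ and $f^*(x_2)$ are disjoint, $D_0^0$ contains no curve $\{b\}\times C_0$.

For $b\in f^{-1}(x_i)$, the divisor cut by $D_0^0$ on $\{b\}\times C_0$ is then the limit of $\varphi_n^*(x_i)$. It has degree $7$ and is $\ge e_ic_i$. For $i=3$ it equals $7c_3$. So the only possible horizontal component of $D_0^0$ is $B\times\{c_3\}$, which we have excluded.

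Consequently $D_0^0$ cuts a fibre $f^*(\varphi(c))$ on every curve $B\times\{c\}$. This defines a morphism $\varphi\colon C_0\to\mathbb P^1$ with $D_0^0=\{f(b)=\varphi(c)\}$. By the previous paragraph $\varphi$ is admissible. Hence $X_0$ is of type $f$. □

**Corollary 3.4.** *If $S_f$ and $S_{f'}$ are deformation equivalent, then $(B',f')$ is isomorphic to $(B,f)$ or to $(B,1-f)$.*

*Proof.* By 3.1, $S_{f'}$ is of type $f$. By 3.2 there are isomorphisms $B'\cong B$ and $C_*\cong C$ carrying $D(f',\psi)$ to some $D(f,\varphi)$. Intersect the three horizontal components with the rest of the curve. We find that the divisors $f'^*(x_i)$ correspond to the divisors $f^*(x_i)$, possibly with $x_1$ and $x_2$ interchanged. A rational function is determined by its fibres over $0,1,\infty$. □

## 4. Upper bounds for the number of deformation types

**Theorem 4.1.** *The minimal surfaces of general type with $K^2\le y$ form at most $y^{O(y)}$ deformation types.*

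We shall recover each surface from a canonical curve, which depends on only $O(y)$ parameters.

The degree of a closed subset of affine space is the sum of the degrees of the projective closures of its irreducible components. We use two forms of Bézout's inequality [He], [HS]:

- The degree does not increase on passing to the closure of the image under an affine linear map.
- If $P$ is closed of dimension $\le k$, then a subset of $P$ defined by any number of equations of degree $\le d$ has at most $d^k\deg P$ irreducible components.

Let $A$ be a smooth curve of genus $g\ge2$. Let $p_1,\dots,p_{3g}$ be distinct points of $A$, the first $g$ of which impose independent conditions on $|K_A|$. Given nonzero tangent vectors $v_j$ at $p_j$, let $\eta_1,\dots,\eta_g$ be the basis of $H^0(K_A)$ dual to $v_1,\dots,v_g$. We call the $g\times3g$ matrix $(\eta_i(v_j))$ a *canonical matrix* of $(A,p_1,\dots,p_{3g})$.

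**Lemma 4.2.** *There is a closed set $P_g$ of $g\times3g$ matrices, of dimension $\le9g$ and degree $g^{O(g)}$, which contains a canonical matrix of every $(A,p_1,\dots,p_{3g})$ as above.*

*Proof.* Put $d=2g+1$, $b=6g$, $m=3g$ and $k=b+m$. A general projection of an embedding of degree $d$ gives a map $x\colon A\to\mathbb P^1$ which is simply branched over $b$ points $u_i\in\mathbb C$. We may assume that the values $w_j=x(p_j)$ are finite and different from the $u_i$.

The data $(A,x,u_1,\dots,u_b,p_1,\dots,p_m)$ are parametrized by a Hurwitz space. It is finite and étale, of degree $\le d^{2b+m}$, over an open subset of the space $\mathbb A^k$ with coordinates $(u,w)$. Taking $v_j=\partial/\partial x$ gives a morphism to the space of matrices, defined where $p_1,\dots,p_g$ are independent. Let $P_g$ be the closure of its image.

Fix a component of the Hurwitz space on which this morphism is somewhere defined, and let $\delta$ be its degree over $\mathbb A^k$. On a suitable smooth projective model $H$ of the component we have two morphisms. One is the projection to $\mathbb P^k$. The other sends a point to the row space of the matrix, in the Plücker embedding of the Grassmannian. Let $\alpha$ and $\beta$ be the pull-backs of the hyperplane classes, so that $\alpha^k=\delta$. We claim that
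$$\alpha^{k-1}\beta\le gmb\,\delta. \tag{4.3}$$

Grant this for the moment. The numbers $s_j=\alpha^{k-j}\beta^j$ satisfy the Khovanskii–Teissier inequalities $s_j^2\ge s_{j-1}s_{j+1}$ [La, §1.6]. If the Plücker image has dimension $j$, then $s_0,\dots,s_j$ are positive. Since the map to $\mathbb P^k$ is generically finite, the degree of the Plücker image is at most
$$s_j\le s_0(s_1/s_0)^j\le\delta\,(gmb)^k .$$
The matrix entries are, up to sign, affine Plücker coordinates. Summing over the components, we get $\deg P_g\le d^{2b+m}(gmb)^k=g^{O(g)}$.

To prove (4.3), let $T\subset H$ be the preimage of a general line of $\mathbb P^k$. Then $\alpha^{k-1}\beta=\deg\beta|_T$. The $u_i$ and $w_j$ are affine linear functions of a coordinate $t$ on the line, with distinct leading coefficients.

Consider the $\mathbb P^1$-bundle over $T$ with fibre coordinate $x$ for $t\ne\infty$ and $x/t$ near $t=\infty$. Let $\mathcal A$ be its normalization in the function field of our family of curves. A finite base change multiplies $\deg\beta|_T$ and $\delta$ by the same number. So by Abhyankar's lemma we may assume that $\mathcal A$ is branched only along the sections $x=u_i$.

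Let $\mathcal E$ be the direct image on $T$ of the relative canonical bundle of a resolution of $\mathcal A$. It has rank $g$, and $\deg\mathcal E\ge0$ by Fujita's theorem [Fu].

Let $\eta$ be a local section of $\mathcal E$ and $s$ a local coordinate on $T$, near a point with $t\ne\infty$. The form $\eta\wedge ds$ is regular on the smooth locus of $\mathcal A$. For $x\ne\infty$, the form $dx\wedge ds$ vanishes only along the ramification curves, and to order one. By normality, $(\eta/dx)\prod_i(x-u_i)$ is regular for $x\neq\infty$. Restricting to the section $p_j$, we see that
$$(\eta/dx)(p_j)\,\prod_i(w_j-u_i)$$
is regular. At points with $t=\infty$, the same argument in the coordinate $x/t$ shows that $(\eta/dx)(p_j)$ is itself regular.

Let $\Theta$ be the divisor of zeros of $\prod_{i,j}(w_j-u_i)$ on $T$; it has degree $mb\,\delta$. Evaluation at the points $p_j$ gives an injection $\mathcal E(-\Theta)\to\mathcal O_T^m$. The saturation of its image has degree $-\deg\beta|_T$. Hence $-\deg\beta|_T\ge-g\deg\Theta$, which is (4.3). □

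*Proof of 4.1.* Let $V$ be a canonical model with $K^2\le y$. The bundle $5K$ is very ample [Bo]. We have $H^1(jK)=0$ for $j\ne0,1$, and $H^2(jK)=0$ for $j\ge2$.

Thus $\mathcal O_V$ is $3$-regular with respect to $5K$. By Mumford's theorem [La, §1.8], $15K$ embeds $V$ in some $\mathbb P^{r-1}$ as a projectively normal surface. The same vanishings show that its ideal sheaf is $4$-regular. So the quartics containing $V$ define $V$, and the relations among them are generated by linear relations [EG].

*Step 1. The surface is determined by a matrix.* Let $A\in|75K|$ be a general curve. It is smooth of genus $g=2850K^2+1$, and $K_A=76K|_A$. Restriction gives $H^0(V,15K)\cong H^0(A,15K)$, and every quartic containing $A$ contains $V$. Moreover $4\deg A<2g$. Hence a quartic through $2g$ distinct points of $A$ contains $V$.

Choose a reduced divisor $Q$ on $A$ in the class $61K|_A$, so that $H^0(A,15K)=H^0(K_A-Q)$. Choose points $p_{r+1},\dots,p_g$ of $Q$ imposing independent conditions on $|K_A|$. Complete them to an independent set $p_1,\dots,p_g$, and add $2g$ further points outside $Q$. Let $M_V\in P_g$ be a canonical matrix of these points.

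The forms $\eta_1,\dots,\eta_r$ are a basis of $H^0(K_A-Q)$. So the last $2g$ columns of the first $r$ rows of $M_V$ are coordinates of $2g$ distinct points of $A\subset\mathbb P^{r-1}$.

Let $R_j$ be the space of forms of degree $j$ in $r$ variables. For any $M\in P_g$, let $I(M)\subset R_4$ be the space of quartics vanishing on the last $2g$ columns of the first $r$ rows of $M$. We have shown that $I(M_V)$ is the space of quartics containing $V$.

*Step 2. Counting strata.* For $a\le2g$ and $a'\le g^5$, consider the reduced locally closed set
$$Z=\{M\in P_g:\ \operatorname{codim}I(M)=a,\ \dim R_1I(M)=a'\}.$$
The space $I(M)$ is the kernel of a matrix whose entries have degree $4$ in $M$. Where this matrix has rank $a$, Cramer's rule gives generators of $I(M)$ whose coefficients have degree $4a$ in $M$.

Expressing both rank conditions by minors, we see that $Z$ is open in a subset of $P_g$ defined by equations of degree $\le8g(g^5+1)$. By 4.2, $Z$ has at most $g^{O(g)}$ irreducible components. The number of possible $(g,r,a,a')$ is polynomial in $y$. So all these strata together have at most $y^{O(y)}$ irreducible components.

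*Step 3. Flatness.* Over $Z$, the spaces $I(M)$ form a vector bundle, and so do the kernels of $R_1\otimes I(M)\to R_5$. The first bundle defines a subscheme of $\mathbb P^{r-1}\times Z$. At the point $M_V$, all relations among the quartics are generated by linear ones, and these lift to a neighbourhood. Hence the subscheme is flat over a neighbourhood of $M_V$.

Let $Z^\circ\subset Z$ be the set over which the subscheme is flat and the fibres are connected surfaces with at most RDPs and ample canonical bundle. It is Zariski open, and every $V$ with $K^2\le y$ occurs over one of the sets $Z^\circ$. Each irreducible component of $Z^\circ$ maps into one connected component of the moduli space. □

If a regular surface has a fibration, the base is $\mathbb P^1$. In that case there is a much smaller bound.

**Proposition 4.4.** *Fix $h\ge2$. The minimal surfaces of general type with $K^2\le y$ which have a fibration of genus $h$ over $\mathbb P^1$ form at most $\exp(O(y))$ deformation types. The implied constant depends on $h$.*

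*Proof.* Let $\pi\colon V\to\mathbb P^1$ be the relative canonical model, with relative dualizing sheaf $\omega$. The bundle $\omega^5$ is relatively very ample. To see this, apply [Bo] after base change to a curve of genus $\ge2$, branched only at smooth fibres.

The Hilbert polynomial of the fibres depends only on $h$. Fix $m$ such that the corresponding Hilbert scheme embeds in the Grassmannian of quotients of the space of forms of degree $m$. Then $V$ is determined by the surjection
$$\operatorname{Sym}^m\pi_*\omega^5\to\pi_*\omega^{5m}.$$
The bundles $\pi_*\omega^5$ and $\pi_*\omega^{5m}$ have bounded rank. They are nef [Vi], and they have degree $O(y)$ by Riemann–Roch. So there are polynomially many possible splitting types. For each of them, the surjection is a matrix of bounded size whose entries are polynomials of degree $O(y)$.

The condition that such a matrix map $\mathbb P^1$ into the Hilbert scheme is given by equations of bounded degree in its $O(y)$ coefficients. The parameter spaces thus have $\exp(O(y))$ irreducible components in all. Over each component, having at most RDPs is an open condition on the resulting flat family of surfaces. By simultaneous resolution [Tj], each component contributes at most one deformation type. □

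## 5. The diffeomorphic covers

Let $(\Gamma,f_0)$ be a triangle pair of degree $N_0$, and let $S=S_{f_0}$. If $B\to\Gamma$ is a connected unramified cover, its composition $f$ with $f_0$ makes $(B,f)$ a triangle pair. The construction of Section 2 commutes with this base change, so $S_B$ is a surface $S_f$.

**Lemma 5.1.** *Let $\Sigma\subset\Gamma$ be a product region of genus $r$ for $S\to\Gamma$. The surfaces $S_B$, with $B\to\Gamma$ of degree $n$ and supported in $\Sigma$, belong to at least*
$$\frac{(n!)^{r-1}}{2nN_0}$$
*different deformation types.*

*Proof.* Lemma 1.2 gives $(n!)^{r-1}$ subgroups of $\pi_1(\Gamma)$. They have index $nN_0$ in the triangle group, so a conjugacy class of subgroups of that group contains at most $nN_0$ of them. We therefore obtain at least $(n!)^{r-1}/(nN_0)$ nonisomorphic triangle pairs. By 3.4, at most two of these give the same deformation type. □

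*Proof of Theorem A.* The upper bound follows from 4.1.

For the lower bound, fix a triangle pair $(\Gamma,f_0)$ of genus $\gamma\ge120$. By 2.7 there is a product region of genus $\gamma-3$. Put
$$n=\Big\lfloor \frac{y}{974(\gamma-1)}\Big\rfloor .$$
By 2.3, the surfaces of 5.1 are minimal of general type, with $K^2=974(\gamma-1)n\le y$. By 1.3 they are all orientedly diffeomorphic. Hence, as $y\to\infty$,
$$\log\mu(y)\ \ge\ (\gamma-4)\log n!-\log(2nN_0)\ =\ \Big(\frac{\gamma-4}{974(\gamma-1)}+o(1)\Big)\,y\log y .$$
For $\gamma\ge120$ the fraction is larger than $1/1000$. □

*Proof of Theorem B.* Start from any triangle pair $(\Gamma,f_0)$, of genus $\gamma\ge5$. By 2.3 and 2.7, the surface $S_{f_0}$ has ample canonical bundle and a product region of genus $r=\gamma-3\ge2$.

Let $\Gamma_1$ and $\Sigma_1$ be given by 1.4. Put $S=S_{f_0}\times_\Gamma\Gamma_1$, and let $N_1$ be the degree of $\Gamma_1\to\mathbb P^1$. The covers of $\Gamma_1$ of degree $n$ supported in $\Sigma_1$ induce connected unramified covers of $S$ of degree $n$. By 1.4 these are all canonically symplectomorphic. By 5.1, applied to $\Gamma_1$, they belong to at least $(n-1)!/(2N_1)$ deformation types. □
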